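\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\DB}{\underline\Omega}
\newcommand{\bZ}{\overline Z}
\newcommand{\bX}{\overline X}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
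\title{$K_2$-regular varieties and their vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $K_2$-regular Cartier divisor on an arbitrary complex variety has no rational vanishing cycles. It follows that Vorst's conjecture holds with $K_2$ in place of $K_{d+1}$, in every dimension $d$, for all singularities admitting an embedded deformation. We also show that $K_n$-regularity satisfies inversion of adjunction when $n\ge2$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
A ring $R$ is {\em $K_n$-regular} if $K_n(R)\to K_n(R[T_1,\dots,T_r])$ is an isomorphism for all $r\ge1$. Regular Noetherian rings have this property for every $n$, and T.~Vorst conjectured conversely that a $K_{d+1}$-regular ring of dimension $d$, essentially of finite type over a field, is regular. In characteristic zero this is a theorem of G.~Corti\~nas, C.~Haesemeyer and C.~Weibel \cite{CHW}.

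Recent work suggests that the bound $d+1$ is far from the truth. Haesemeyer and Weibel \cite{HW} proved that $K_2$-regular affine algebras in characteristic zero are normal; they, and W.~Shen \cite{Shen}, improved Vorst's bound for local complete intersections; Haesemeyer and G.~Henderson-Walshe \cite{HHW} proved that $K_2$-regular toric varieties are smooth; and M.~Satriano and Shen \cite{SS} have studied finite quotient singularities. One is led to the following dimension-free form of Vorst's problem:
\begin{center}\em Is every $K_2$-regular complex variety smooth?\end{center}

We answer this for several large classes of singularities, which are defined by their deformations rather than by the shape of their equations:

\begin{theorem}\label{thm_cases}
Let $X$ be a complex variety, of any dimension, and $x\in X$ a closed point. Then $\cO_{X,x}$ is not $K_2$-regular in each of the following cases:
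\begin{enumerate}\itemsep0pt
\item[(i)] it has an embedded deformation, i.e., $\widehat\cO_{X,x}\cong Q/fQ$ for some complete Noetherian local ring $Q$ and non-zero-divisor $f\in\m_Q^2$;
\item[(ii)] it is a complete intersection which is not regular;
\item[(iii)] $X$ has a one-parameter deformation whose Milnor fibre at $x$ is not $\Q$-acyclic;
\item[(iv)] $X$ is smoothable, but is not a rational homology manifold at $x$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the ring $Q$ in (i), nor about the total space and general fibre of the deformation in (iii), and the singularities need not be isolated or Cohen--Macaulay. We do not answer the question for all varieties: in particular, rigid singularities are not covered by the theorem.

These cases are derived in Section \ref{subsection_consequences} from our main result, which says that $K_2$-regular fibres behave like smooth fibres in the local acyclicity theorem:

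\begin{theorem}\label{thm_main}
Let $Z$ be a complex variety, $f\in\cO(Z)$ a non-zero-divisor, and $X\subseteq Z$ its zero scheme. If $X$ is $K_2$-regular, then the complex of vanishing cycles $\phi_f\Q_Z$ is zero.
\end{theorem}

The index $2$ is optimal in both theorems; see Remark \ref{rem_sharp}. The proof also gives the analogue for $K$-regularity of the fact that a local ring is regular if its quotient by a non-zero-divisor is regular:

\begin{theorem}\label{thm_adjunction}
Let $Z$, $f$, $X$ be as in Theorem \ref{thm_main}, and let $n\ge2$. If $X$ is $K_n$-regular, then so is an open neighbourhood of $X$ in $Z$.
\end{theorem}

Section \ref{section_forms} uses cdh-descent, in the form established by Corti\~nas, Haesemeyer, M.~Walker and Weibel \cite{CHWW}, to express $K$-regularity as a comparison between derived differential forms on a variety and forms on its hyperresolution. It then describes the vanishing cycles by forms on the scheme-theoretic special fibre of a hyperresolution of $Z$. In Section \ref{section_main} we show that, in a range of degrees, the defect of this comparison on $Z$ is both $f$-torsion-free and generated by torsion classes coming from the vanishing cycles. It must therefore vanish, and a weight argument shows that this range of degrees detects all vanishing cycles.

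The idea of lifting coherent cohomology classes off a special fibre by first lifting them to a constant sheaf is due to P.~Du Bois and P.~Jarraud \cite{DJ}. It was used by S.~Kov\'acs and K.~Schwede \cite{KS} to prove that Du Bois singularities deform, and by R.~Friedman and R.~Laza \cite{FL} to prove constancy of Hodge numbers in families of higher Du Bois local complete intersections. Proposition \ref{prop_key} is a local version of that idea, for derived forms.

\subsection*{Notation, conventions, etc.}
A {\em variety} is a separated $\C$-scheme of finite type, possibly reducible or non-reduced. We call it $K_n$-regular if all its local rings are. A {\em one-parameter deformation} of $X$ is a pair $(Z,f)$ as in Theorem \ref{thm_main}; it is a {\em smoothing} if $Z\setminus X$ is smooth and equidimensional. We write $\psi_f$ for nearby cycles and $\phi_f\Q_Z=\Cone(\Q_X\to\psi_f\Q_Z)$, whose stalks are the reduced cohomology of the Milnor fibres.

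Complexes are indexed cohomologically, and $D^{\le a}$ denotes those with no cohomology in degrees $>a$. Coherent sheaves are tacitly analytified when necessary. De Rham complexes are taken in the analytic topology, and are filtered by letting $F^p$ consist of the forms of degree $\ge p$. A filtered complex of vector spaces $A$ is {\em strict} if $H^*(F^pA)\to H^*(A)$ is injective for all $p$.

\section{Differential forms on hyperresolutions}\label{section_forms}
In this section we translate the hypothesis and the conclusion of Theorem \ref{thm_main} into statements about differential forms.

\subsection{Review of the Du Bois complex and $K$-regularity}
By a {\em hyperresolution} $\pi:W_\bullet\to Z$ we mean a finite cubical diagram of smooth varieties, proper over $Z$, which is of cohomological descent for the cdh topology; those constructed in \cite{GNPP} are examples. It is {\em adapted} to a closed subscheme $X\subseteq Z$ if, in every connected component $W$ of every term, the reduced preimage of $X$ is either a simple normal crossing divisor $E$ (possibly empty) or all of $W$. In the two cases we set respectively
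\[\cI^p_W:=\Omega^p_W(\log E)(-E),\qquad \cI^p_W:=0.\]
Adapted hyperresolutions exist, and the graded pieces of the Du Bois complexes \cite{DuBois} of $Z$ and $X$ are
\[\DB^p_Z=R\pi_*\Omega^p_{W_\bullet},\qquad\DB^p_X=R\pi_*(\Omega^p_{W_\bullet}/\cI^p_{W_\bullet}).\]
They compute the cdh cohomology of $\Omega^p_{-/\C}$ \cite{HJ}. The total complex $\DB^\bullet_Z$ resolves $\C_Z$, and if $Z$ is proper then $R\Gamma(Z,\DB_Z^\bullet)$ is strict and induces the Hodge filtration.

Let $L\Omega^p_Z$ be the $p$-th derived exterior power of the cotangent complex of $Z/\C$, and set
\[\cC^p_Z:=\Cone(L\Omega^p_Z\To\DB^p_Z).\]
This has coherent cohomology, lies in $D^{\le\dim Z}$, and is compatible with \'etale localisation.

\begin{proposition}[Corti\~nas--Haesemeyer--Walker--Weibel]\label{prop_criterion}
The local ring $\cO_{Z,z}$ is $K_n$-regular if and only if $(\cC^p_Z)_z\in D^{\le p-n-1}$ for all $p\ge0$.
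\end{proposition}
\begin{proof}
Put $R=\cO_{Z,z}$. Let $\cC^p$ be the stalk in question, and $\cC^p_\Q$ the cone of $L\Omega^p_{R/\Q}\to R\Gamma_{\rm cdh}(R,\Omega^p_{-/\Q})$. It is proved in \cite{CHWW} that $R$ is $K_n$-regular if and only if $NK_j(R)=0$ for all $j\le n$, and that $NK_j(R)$ is the tensor product of $T\Q[T]$ with the $j$-th homology of the cone of the map from Hochschild homology over $\Q$ to its cdh-fibrant replacement. By the Hodge decomposition, this reads
\begin{equation}\label{eq_NK}
NK_j(R)\cong\bigoplus_pH^{p-j}(\cC^p_\Q)\otimes_\Q T\Q[T].
\end{equation}
So $K_n$-regularity means that $\cC_\Q^p\in D^{\le p-n-1}$ for all $p$. The transitivity triangle for $\Q\to\C\to R$ gives a finite filtration of $\cC^p_\Q$ with graded pieces $\Omega^a_{\C/\Q}\otimes_\C\cC^{p-a}$, for $0\le a\le p$, in which $a=0$ is the top quotient. The equivalence with the stated condition follows by induction on $p$.
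\end{proof}

Only finitely many $p$ impose a condition, so the $K_n$-regular locus of a variety is open. Also, $K_n$-regularity implies $K_{n-1}$-regularity.

\begin{lemma}\label{lem_Bertini}
If $X$ is a $K_n$-regular variety and $H\subseteq X$ is a general member of a base point free linear system, then $H$ is $K_n$-regular.
\end{lemma}
\begin{proof}
The subscheme $H$ is a Cartier divisor, and a hyperresolution of $X$ restricts to one of $H$ by Bertini's theorem. The conormal triangle for derived forms maps to the conormal sequences on the terms of the hyperresolution, giving triangles
\[\cC^{p-1}_H(-H)\To\cC^p_X\otimes^L\cO_H\To\cC^p_H.\]
Now apply Proposition \ref{prop_criterion} and induction on $p$.
\end{proof}

\subsection{The complex of vanishing forms}
It is convenient to compactify, and to make a ramified base change.

\begin{definition}\label{def_prepared}
Let $\bZ_0\to\PP^1$ be a morphism from a projective variety, and let $Y_\bullet\to\bZ_0$ be a hyperresolution which is adapted to the fibre over $0$ and whose terms are smooth over $\infty$. Let $e\ge1$ be divisible by all multiplicities of the resulting normal crossing divisors over $0$. The base change $g:\bZ\to\PP^1$ of $\bZ_0$ along $t\mapsto t^e$ will be called a {\em prepared family}. We write $i:\bX\to\bZ$ for its fibre $t=0$, and $j:U\to\bZ$ for the complement.
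\end{definition}

Fix a prepared family, and a hyperresolution $\pi:W_\bullet\to\bZ$ adapted to $\bX$. Put $\theta=dt/t$, and define
\[\cD^p_W:=\cI^p_W\otimes\pi^*g^*\cO_{\PP^1}([0]),\qquad D^p:=R\pi_*\cD^p_{W_\bullet}.\]
Thus $\cD^p_W=t^{-1}\cI^p_W$ near $t=0$, and $\cD^p_W=\Omega^p_W$ elsewhere. If $W$ does not map into $\bX$, then $\cD^\bullet_W$ is the logarithmic de Rham complex twisted by an effective divisor supported on $E$, so the inclusion $\Omega_W^\bullet(\log E)\subseteq\cD^\bullet_W$ is a quasi-isomorphism. Hence
\[D^\bullet\simeq Rj_*\C_U,\qquad R\pi_*\cI^\bullet\simeq j_!\C_U.\]
Since $\cI^\bullet$ is stable under multiplication by $\theta$ near $t=0$, there is a filtered map from $(\Omega^\bullet/\cI^\bullet)[\theta]:=\Omega^\bullet/\cI^\bullet\oplus\theta\,(\Omega^{\bullet-1}/\cI^{\bullet-1})$ to $\cD^\bullet/\cI^\bullet=\cD^\bullet/t\cD^\bullet$. Applying $R\pi_*$, we define the filtered complex of {\em vanishing forms}
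\[\Phi^\bullet:=\Cone\big(\DB^\bullet_{\bX}[\theta]\To D^\bullet/t\big).\]
Its $p$-th graded piece is $\Phi^p[-p]$, where
\[\Phi^p=\Cone\big(\DB^p_{\bX}\oplus\theta\,\DB^{p-1}_{\bX}\To D^p/t\big).\]
The $\Phi^p$ have bounded coherent cohomology supported on $\bX$, and only finitely many are non-zero.

\begin{lemma}\label{lem_Deligne}
The inclusions $\Omega_W^\bullet(\log E)\subseteq\cD_W^\bullet$ induce a filtered quasi-isomorphism to $R\Gamma(\bZ,D^\bullet)$ from the complex by which Deligne \cite{Deligne} defines the Hodge filtration on $H^*(U,\C)$.
\end{lemma}
\begin{proof}
Deligne's complex is strict, and the map induces the identity of $H^*(U,\C)$. So it is enough to show that $R\Gamma(\bZ,D^\bullet)$ is strict and induces the Hodge filtration.

The definition of $D^\bullet$ makes sense for any variety $T$ over $\bZ$. Up to a twist by a line bundle, $D^p_T$ is the fibre of the map from $\DB^p_T$ to the Du Bois complex of its fibre over $0$. Therefore $T\mapsto R\Gamma(T,D_T^\bullet)$ is a functor to filtered complexes which satisfies cdh-descent and inverts proper morphisms that are isomorphisms away from $t=0$. In particular it may be computed for $\bZ$ by the diagram $\widetilde Y_\bullet$ obtained from $Y_\bullet$ by base change, discarding the components over $0$, and normalising. Away from $t=0$ this is a hyperresolution of $U$.

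Locally on a term of $Y_\bullet$ the map to $\PP^1$ is $\prod z_a^{m_a}$, with $m_a\mid e$. So the corresponding term $\widetilde Y$ is locally the quotient by a finite group $G$ of a polydisc $\Delta$ with coordinates $w_a$, where $z_a=w_a^{e/m_a}$ for the variables occurring in the product, and $t$ is a constant multiple of $\prod w_a$. The divisor $E$ of $t$ on $\Delta$ is reduced, and so $\cD^p_\Delta=\Omega^p_\Delta(\log E)$. The Du Bois complex of a finite quotient is given by taking invariants \cite[\S5]{DuBois}; hence $D^p_{\widetilde Y}$ is the sheaf $\Omega^p_\Delta(\log E)^G$.

Thus $D^\bullet_{\widetilde Y}$ is Steenbrink's logarithmic complex of the $V$-manifold $\widetilde Y$. On global sections it is filtered quasi-isomorphic to the logarithmic complex of any normal crossing compactification of $\widetilde Y\setminus\{t=0\}$ which dominates $\widetilde Y$ \cite[\S1]{Steenbrink}. Choosing such compactifications compatibly over the finite diagram, we obtain Deligne's complex for $U$.
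\end{proof}

The next proposition contains all the Hodge theory that we need.

\begin{proposition}\label{prop_Hodge}
Let $\bZ\to\PP^1$ be a prepared family.
\begin{enumerate}\itemsep0pt
\item[(i)] The complex $\Phi^\bullet$ has the same support as the unipotent part of $\phi_t\Q_{\bZ}$.
\end{enumerate}
Suppose moreover that $x$ is an isolated point of the union of the supports of the $\Phi^p$. Then:
\begin{enumerate}\itemsep0pt
\item[(ii)] The stalk $\Phi^\bullet_x$ is strict.
\item[(iii)] There exist $p,q$ such that $q\ge p-1$ and $H^q(\Phi^p)_x\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $G^\bullet:=\Cone(\DB^\bullet_{\bX}\to D^\bullet/t)$. This is filtered quasi-isomorphic to $\Cone(\DB^\bullet_{\bZ}\to D^\bullet)$, and so it represents $i^!\C[1]$. There is a triangle of filtered complexes
\begin{equation}\label{eq_dR}
\theta\,\DB^{\bullet-1}_{\bX}\To G^\bullet\To\Phi^\bullet.
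\end{equation}

We compare this with M.~Saito's mixed Hodge modules \cite{Saito90}. Let $\psi_1$, $\phi_1$ be the unipotent nearby and vanishing cycle functors, shifted so as to be exact. Recall that $i^*$ is the cone of ${\rm can}:\psi_1\to\phi_1$, that $i^![1]$ is the cone of ${\rm var}:\phi_1\to\psi_1(-1)$, and that $N={\rm can}\circ{\rm var}$ is nilpotent. Let $P$ be the cone of $N:\phi_1\Q_{\bZ}\to\phi_1\Q_{\bZ}(-1)$. The octahedral axiom gives a triangle of complexes of mixed Hodge modules
\begin{equation}\label{eq_MHM}
\Q_{\bX}(-1)[-1]\To i^!\Q_{\bZ}[1]\To P.
\end{equation}
On underlying complexes of sheaves, the first arrows of (\ref{eq_dR}) and (\ref{eq_MHM}) are elements of $H^2_{\bX}(\bZ,\C)$. By naturality, each is pulled back from a generator of $H^2_{\{0\}}(\PP^1,\C)$. So they agree up to a non-zero scalar, and the two triangles of complexes of $\C$-sheaves are isomorphic. As $N$ is nilpotent, this proves (i).

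The long exact sequence of (\ref{eq_MHM}) is a sequence of mixed Hodge structures
\begin{equation}\label{eq_long}
H^{m-1}(\bX)(-1)\to H^{m+1}_{\bX}(\bZ)\to H^m(\bX,P)\to H^m(\bX)(-1)\to H^{m+2}_{\bX}(\bZ),
\end{equation}
in which the four outer terms carry Deligne's structures \cite{Saito00}. By Lemma \ref{lem_Deligne}, the global sections of the first two terms of (\ref{eq_dR}) are strict and induce the Hodge filtrations on these outer terms. Morphisms of mixed Hodge structures are strict. Comparing the long exact sequences of (\ref{eq_dR}) and of its $F^p$, we deduce that $R\Gamma(\bX,\Phi^\bullet)$ is strict, and that every map in (\ref{eq_long}) is strict when the middle term is given the filtration $F$ coming from $\Phi^\bullet$. (We will not need to know that this is its Hodge filtration.) Since $x$ is isolated in the support, $\Phi^\bullet_x$ is a filtered direct summand of $R\Gamma(\bX,\Phi^\bullet)$. This proves (ii).

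By (ii) we have $P_x\neq0$. By (i), near $x$ each $\phi_1({}^p\cH^a\Q_{\bZ})$ is supported at $x$, and so is a mixed Hodge structure $V^a$. Let $m+1$ be the least $a$ for which $V^a\ne0$. Then
\[M:=H^m(P)_x=\Ker\big(N:V^{m+1}\to V^{m+1}(-1)\big)\]
is a non-zero Hodge substructure of $H^m(\bX,P)$. The module ${}^p\cH^{m+1}\Q_{\bZ}$ has weights $\le m+1$. For a pure Hodge module of weight $w$, the weight filtration on $\phi_1$ is the monodromy filtration centred at $w$, so $\Ker N$ has weights $\le w$. By exactness of $\phi_1$ and left exactness of kernels, $M$ has weights $\le m+1$.

Suppose that (iii) is false. Then ${\rm gr}_F^pM_\C=H^{m-p}(\Phi^p)_x$ vanishes whenever $2p\le m+1$, so $M_\C\subseteq F^rH^m(\bX,\Phi^\bullet)$ for some $r$ with $2r\ge m+2$. But a mixed Hodge structure of weights $\le m+1$ which is equal to its $F^r$ is zero. Applying this to the image of $M$ in $H^m(\bX)(-1)$ shows that $M$ lies in the image of $H^{m+1}_{\bX}(\bZ)$. On that image $F$ is the Hodge filtration, by strictness of (\ref{eq_long}), and so $M=0$. This contradiction proves (iii).
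\end{proof}

\section{Deformations of $K_2$-regular varieties}\label{section_main}
\subsection{The main vanishing theorem}
Let $\bZ\to\PP^1$ be a prepared family, and let $Z\subseteq\bZ$ be an open subscheme on which $t$ is a regular function and a non-zero-divisor. Put $X=Z\cap\bX$. We begin by constructing derived logarithmic forms on $Z$, for which purpose we assume that $Z$ is affine.

Embed $Z$ in $V=\A^N\times\A^1$, with $t$ as last coordinate. Choose a Tate resolution $\cO_V[y]\to\cO_Z$, i.e., a quasi-isomorphism from a free graded-commutative dg algebra with finitely many generators $y$ in each negative degree. The part of $\Omega^\bullet_V\otimes\C[y,dy]$ of form degree $p$, with its internal differential, represents $L\Omega^p_Z$. Set
\[L^\bullet:=\Omega^\bullet_V(\log t)\otimes\C[y,dy].\]
Its part $L^p$ of form degree $p$ is a bounded above complex of finite free $\cO_V$-modules, acyclic outside $Z$. We restrict these sheaves to $Z$. Since $t$ is a non-zero-divisor on $Z$, the algebra $\cO_V[y]/t$ is a Tate resolution of $\cO_X$. Therefore
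\begin{equation}\label{eq_L}
L^p/tL^p=L\Omega^p_X\oplus\theta\,L\Omega^{p-1}_X,\qquad tL^p=\Ker(L\Omega^p_Z\twoheadrightarrow L\Omega^p_X).
\end{equation}

Represent $R\pi_*$ by Godement resolutions. Sending $y,dy$ to zero and pulling forms back to $W_\bullet$ gives a commutative square of filtered complexes
\begin{equation}\label{eq_square}
\begin{array}{ccc}
L^\bullet&\To&D^\bullet\\
\downarrow&&\downarrow\\
\DB^\bullet_X[\theta]&\To&D^\bullet/t.
\end{array}
\end{equation}
Define
\[B^p:=\Cone(L^p\to D^p),\qquad B^{\le p}:=\Cone(L^\bullet/F^{p+1}\to D^\bullet/F^{p+1}).\]
Then $B^p$ is bounded above with coherent cohomology, and $B^{\le p}$ is an iterated extension of the $B^a[-a]$ for $a\le p$. Writing $B^p/t$ for the cone of multiplication by $t$, the identities (\ref{eq_L}) give triangles
\begin{gather}
\cC^p_X\oplus\cC^{p-1}_X\To B^p/t\To\Phi^p,\label{eq_modt}\\
B^p\To\cC^p_Z\To\cC^p_X.\label{eq_adj}
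\end{gather}
Indeed, the first is the octahedral triangle of $L^p/t\to\DB^p_X\oplus\theta\,\DB_X^{p-1}\to D^p/t$. For the second, multiplication by $t$ identifies $B^p$ with the cone of $tL^p\to R\pi_*\cI^p$.

Finally, let $A^\bullet\subseteq L^\bullet$ be the image of the sheaf-theoretic pullback $g^{-1}\Omega^\bullet_{\A^1}(\log 0)$, and put $T^\bullet:=\Cone(A^\bullet\to D^\bullet)$. The square (\ref{eq_square}) induces a map
\[T^\bullet\To\Phi^\bullet,\]
which is a quasi-isomorphism. Indeed, both sides are acyclic outside $X$. At a point of $X$, the complexes $A^\bullet$ and $\DB^\bullet_X[\theta]$ both have cohomology $\C\oplus\C\theta$, while $D^\bullet\to D^\bullet/t$ is a quasi-isomorphism because $R\pi_*\cI^\bullet\simeq j_!\C$. By construction, the composite $T^\bullet\to\Phi^\bullet/F^{p+1}$ factors through $B^{\le p}$.

\begin{proposition}\label{prop_key}
Suppose that $X$ is $K_n$-regular, and that $x\in X$ is an isolated point of the union of the supports of the $\Phi^p$. Then $H^q(\Phi^p)_x=0$ whenever $q\ge p-n+1$.
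\end{proposition}
\begin{proof}
We work in the analytic topology near $x$. By Proposition \ref{prop_criterion} and (\ref{eq_modt}),
\begin{equation}\label{eq_iso1}
\cH^q(B^p/t)\cong\cH^q(\Phi^p)\qquad\mbox{for }q\ge p-n.
\end{equation}
It therefore suffices to prove, by induction on $p$, that $\cH^q(B^p)$ vanishes near $x$ for $q\ge p-n+1$.

The inductive hypothesis (which is empty when $p=0$) implies that $\cH^m(B^{\le p-1})$ vanishes near $x$ for $m\ge2p-n-1$. Hence, near $x$,
\begin{equation}\label{eq_iso2}
\cH^q(B^p)\cong\cH^{p+q}(B^{\le p})\qquad\mbox{for }q\ge p-n.
\end{equation}
For such $q$ we obtain a map of sheaves $\lambda:\cH^{p+q}(T^\bullet)\to\cH^q(B^p)$. Consider the maps of stalks
\[H^{p+q}(T^\bullet)_x\stackrel\lambda\To H^q(B^p)_x\To H^q(\Phi^p)_x\To H^{p+q}(\Phi^\bullet/F^{p+1})_x.\]
Since $T^\bullet\simeq\Phi^\bullet$ and $\Phi^\bullet_x$ is strict by Proposition \ref{prop_Hodge}(ii), the composite is surjective and the last arrow is injective. Using (\ref{eq_iso1}), we conclude that
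\begin{equation}\label{eq_onto}
H^{p+q}(T^\bullet)_x\stackrel\lambda\To H^q(B^p)_x\To H^q(B^p/t)_x\quad\mbox{is surjective for }q\ge p-n.
\end{equation}

Now fix $q\ge p-n+1$. Applying (\ref{eq_onto}) in degree $q-1$ shows that $H^{q-1}(B^p)_x\to H^{q-1}(B^p/t)_x$ is surjective; so multiplication by $t$ is injective on $H^q(B^p)_x$. On the other hand, near $x$ the sheaf $\cH^{p+q}(T^\bullet)$ is supported at $x$. Hence the image of $\lambda$ consists of sections of the coherent sheaf $\cH^q(B^p)$ supported at $x$, and these are killed by a power of $t$. Thus $\lambda=0$ in degree $q$.

Applying (\ref{eq_onto}) in degree $q$ now gives $H^q(B^p/t)_x=0$, and so $H^q(B^p)_x=0$ by Nakayama's lemma. Since $B^p$ is bounded above with coherent cohomology, these vanishings hold on a common neighbourhood of $x$. This completes the induction.
\end{proof}

\begin{theorem}\label{thm_technical}
Let $\bZ\to\PP^1$ be a prepared family, and $Z\subseteq\bZ$ an open subscheme on which $t$ is a regular function and a non-zero-divisor. If $X=Z\cap\bX$ is $K_2$-regular, then $\Phi^p|_Z=0$ for all $p$.
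\end{theorem}
\begin{proof}
We argue by induction on $\dim\bZ$, there being nothing to prove if $\bZ$ is empty. In the notation of Definition \ref{def_prepared}, let $H\subseteq\bZ$ be the preimage of a general hyperplane section of $\bZ_0$. By Bertini's theorem, the restriction of $Y_\bullet$ exhibits $H$ as a prepared family, with the same $e$. Since $H$ contains no associated point of $Z$ or $X$, the function $t$ is a non-zero-divisor on $H\cap Z$. Moreover $H\cap X$ is $K_2$-regular by Lemma \ref{lem_Bertini}. So the complexes $\Phi^p_H$ attached to $H$ vanish on $H\cap Z$.

The preimage of $H$ is transverse to each term of $W_\bullet$ and to all strata of its divisor $E$. The conormal sequences for $\Omega^p$, $\cI^p$ and $\cD^p$ are then exact and are compatible with the maps defining $\Phi^p$. They give triangles
\[\Phi^{p-1}_H(-H)\To\Phi^p\otimes^L\cO_H\To\Phi^p_H.\]
By Nakayama's lemma, the support of $\Phi^p|_Z$ does not meet $H$. Since $H$ is a general member of an ample, base point free linear system, this support is finite.

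If some $\Phi^p|_Z$ were non-zero, the union of the supports would therefore have an isolated point $x\in X$. Proposition \ref{prop_key}, with $n=2$, says that $H^q(\Phi^p)_x=0$ whenever $q\ge p-1$. This contradicts Proposition \ref{prop_Hodge}(iii).
\end{proof}

\subsection{Consequences for Vorst's problem}\label{subsection_consequences}
We now deduce the theorems of the introduction.

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_adjunction}]
Both assertions are local. So we may assume that the ambient variety, which we rename $Z_0$, is affine. Let $\bZ_0$ be the scheme-theoretic closure of the graph of $f$ in $\PP^N\times\PP^1$, and choose a hyperresolution adapted to the fibre over $0$. By generic smoothness, after applying an automorphism of $\PP^1$ fixing $0$ and shrinking $Z_0$ around $X$, we may assume that its terms are smooth over $\infty$. Choose $e$ as in Definition \ref{def_prepared}, and so divisible that the $e$-th power of the monodromy of $\phi_f\Q_{Z_0}$ is unipotent.

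Let $Z\subseteq\bZ$ be the preimage of $Z_0$ in the resulting prepared family, so that $\cO_Z=\cO_{Z_0}[t]/(t^e-f)$. Then $t$ is a non-zero-divisor on $Z$ with zero scheme $X$, and so $\Phi^p|_Z=0$ for all $p$ by Theorem \ref{thm_technical}. By Proposition \ref{prop_Hodge}(i), the unipotent part of $\phi_t\Q_Z$ vanishes. But $\phi_t\Q_Z\cong\phi_f\Q_{Z_0}$, and its monodromy is unipotent by the choice of $e$. This proves Theorem \ref{thm_main}.

Suppose now that $X$ is $K_n$-regular, with $n\ge2$. Since $\Phi^p|_Z=0$, the triangle (\ref{eq_modt}) shows that $B^p/t\in D^{\le p-n-1}$. By Nakayama's lemma the stalks of $B^p$ along $X$ lie in $D^{\le p-n-1}$, and by (\ref{eq_adj}) so do those of $\cC^p_Z$. Hence $\cO_{Z,x}$ is $K_n$-regular for all $x\in X$. This ring is free of rank $e$ over $\cO_{Z_0,x}$, so the transfer shows that $NK_j(\cO_{Z_0,x})$ is killed by $e$ for $j\le n$. These groups are $\Q$-vector spaces by (\ref{eq_NK}), and so they vanish. Thus $X$ lies in the $K_n$-regular locus of $Z_0$, which is open.
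\end{proof}

\begin{corollary}
Let $Z\to S$ be a proper, flat morphism to a smooth curve, and suppose that the fibre over $s\in S$ is $K_2$-regular. Then the specialisation map from the rational cohomology of this fibre to that of a nearby fibre is an isomorphism. In particular, the local monodromy around $s$ is trivial.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm_main} to a local parameter at $s$, and use proper base change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cases}]
Suppose that $\cO_{X,x}$ is $K_2$-regular; after shrinking, so is $X$. Case (iii) then contradicts Theorem \ref{thm_main}. In case (iv), let $(Z,f)$ be a smoothing, of relative dimension $d$. Then $\Q_X[d]\cong\psi_f\Q_Z[d]$ is Verdier self-dual, which means that $X$ is a rational homology manifold. Case (ii) is an instance of (i): in a minimal presentation of the completed local ring, omit one equation.

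It remains to reduce (i) to (iii). Embed $X$ in $\A^N$, with coordinates $z$ and with $x$ as the origin. Let $u$ be a column of generators of its ideal, and let $\rho$ be a matrix whose rows generate the relations among them. Lift the coefficient field $\C$ and the coordinates $z$ to $Q$, obtaining a surjection $\C[[z,t]]\to Q$ with $t\mapsto f$. As $f$ is a non-zero-divisor, the kernel is generated by the entries of a column $u+tv$, and the relations lift:
\[(\rho+t\sigma)(u+tv)=0\]
for some matrix $\sigma$. By Artin approximation \cite{Artin}, this equation has a solution $(v',\sigma')$ on an \'etale neighbourhood of the origin in $\A^{N+1}$ which agrees with $(v,\sigma)$ at the origin. Let $Z$ be the zero scheme of $u+tv'$. Its fibre $t=0$ is \'etale over $X$, hence $K_2$-regular. Since the relations lift, $t$ is a non-zero-divisor on $Z$ near $x$. The linear parts of the equations have not changed, so $t\in\m_{Z,x}^2$.

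A theorem of N.~A'Campo \cite{ACampo} states that, for a function lying in the square of the maximal ideal of any complex analytic germ, the Lefschetz number of the monodromy on the Milnor fibre is $0$. For a $\Q$-acyclic Milnor fibre it would be $1$. So we are in case (iii).
\end{proof}

\begin{remark}\label{rem_sharp}
Neither Theorem \ref{thm_cases} nor Theorem \ref{thm_main} holds with $K_1$ in place of $K_2$. For the node $X=\Spec\C[a,b]/(ab)$ one has $\cC_X^0=0$ and $\cC^p_X\in D^{\le-1}$ for $p\ge1$, so $X$ is $K_1$-regular. Its Milnor fibre is an annulus, whose $H^1$ has type $(1,1)$. This gives a non-zero class in $H^0(\Phi^1)$, just outside the range of Proposition \ref{prop_key} for $n=1$.
\end{remark}

\begin{remark}
The arguments above need a deformation of $X$ as input. They show that a singular $K_2$-regular complex variety, if there is one, has no embedded deformation at any closed point, and has only $\Q$-acyclic Milnor fibres in all of its one-parameter deformations. We do not know whether such a variety exists.
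\end{remark}

\begin{thebibliography}{99}\itemsep0pt
\bibitem{ACampo} N.~A'Campo, Le nombre de Lefschetz d'une monodromie, {\em Indag. Math.} 35 (1973), 113--118.
\bibitem{Artin} M.~Artin, Algebraic approximation of structures over complete local rings, {\em Publ. Math. IH\'ES} 36 (1969), 23--58.
\bibitem{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel, Bass' $NK$ groups and cdh-fibrant Hochschild homology, {\em Invent. Math.} 181 (2010), 421--448.
\bibitem{CHW} G.~Corti\~nas, C.~Haesemeyer and C.~Weibel, $K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst, {\em J. Amer. Math. Soc.} 21 (2008), 547--561.
\bibitem{Deligne} P.~Deligne, Th\'eorie de Hodge III, {\em Publ. Math. IH\'ES} 44 (1974), 5--77.
\bibitem{DuBois} P.~Du Bois, Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere, {\em Bull. Soc. Math. France} 109 (1981), 41--81.
\bibitem{DJ} P.~Du Bois and P.~Jarraud, Une propri\'et\'e de commutation au changement de base des images directes sup\'erieures du faisceau structural, {\em C. R. Acad. Sci. Paris S\'er. A} 279 (1974), 745--747.
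\bibitem{FL} R.~Friedman and R.~Laza, Higher Du Bois and higher rational singularities, {\em Duke Math. J.} 173 (2024).
\bibitem{GNPP} F.~Guill\'en, V.~Navarro Aznar, P.~Pascual Gainza and F.~Puerta, {\em Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Math. 1335, Springer, 1988.
\bibitem{HHW} C.~Haesemeyer and G.~Henderson-Walshe, $K_2$-regularity is equivalent to smoothness for toric varieties, arXiv:2608.27761.
\bibitem{HW} C.~Haesemeyer and C.~Weibel, $K_2$-regularity and normality, preprint, 2025.
\bibitem{HJ} A.~Huber and C.~J\"order, Differential forms in the h-topology, {\em Algebr. Geom.} 1 (2014), 449--478.
\bibitem{KS} S.~Kov\'acs and K.~Schwede, Du Bois singularities deform, {\em Adv. Stud. Pure Math.} 70 (2016), 49--65.
\bibitem{Saito90} M.~Saito, Mixed Hodge modules, {\em Publ. RIMS} 26 (1990), 221--333.
\bibitem{Saito00} M.~Saito, Mixed Hodge complexes on algebraic varieties, {\em Math. Ann.} 316 (2000), 283--331.
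\bibitem{SS} M.~Satriano and W.~Shen, $K$-regularity for finite quotient singularities, arXiv:2609.21043.
\bibitem{Shen} W.~Shen, On higher Du Bois singularities and $K$-regularity, preprint, 2025.
\bibitem{Steenbrink} J.~Steenbrink, Mixed Hodge structure on the vanishing cohomology, in {\em Real and complex singularities (Oslo, 1976)}, Sijthoff and Noordhoff, 1977, 525--563.
\end{thebibliography}
\end{document}
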